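\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ra}{\rightarrow}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Q}{{\mathbb Q}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cS}{{\cal S}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\proof}{\noindent{\bf Proof:}\ \ }
\newcommand{\ep}{\hfill$\blacksquare$\medskip}

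\begin{document}
\title{Thermalization of Interacting Quantum Walks and Spin Chains by Temporal Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
We study the unitary dynamics of infinitely many interacting quantum walkers, or spins, on $\Z$, when each time step is drawn at random and acts in the same way at all sites. There is no bath, no spatial disorder and no averaging over the disorder. We prove that for almost every i.i.d.\ sequence of steps, the space-time averages of local observables are asymptotically those of translation invariant states fixed by each step separately. The convergence is uniform in the size of the system and in the initial state, which may depend on the sequence. The proof rests on an invariance principle valid for all stationary sequences.

We determine the fixed states for two models with generic coin distributions. Fermionic walkers with any non-trivial on-site interaction reach local equilibrium, and the randomly kicked Ising chain heats to infinite temperature. The results extend to Markovian drives in continuous time. In particular, an Ising chain in a longitudinal field heats to infinite temperature as soon as its uniform transverse field jumps between two values. As a by-product, every subshift of $\{1,\dots,q\}^\Z$ carries a probability measure invariant under all its automorphisms.
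\end{abstract}

\section{Introduction}

A quantum walk with {\it temporal disorder} is a unitary dynamics on a lattice whose coin matrix is drawn afresh at each time step and applied at all sites simultaneously. For a single walker, Joye \cite{J} and Ahlbrecht, Vogts, Werner and Werner \cite{avww} proved that the position, averaged over the coins, drifts at a velocity $\overline r$ fixed by the shift and spreads diffusively. See \cite{hj} for correlated coins, and \cite{p}, \cite{ks}, \cite{hks} for fluctuating potentials. The question behind these works is how a unitary evolution comes to behave irreversibly when its parameters fluctuate in time. For one walker, a Fourier transform reduces it to the study of products of finite random matrices.

For interacting particles at positive density, the question becomes that of the approach to equilibrium, and no such reduction is available. A generic driven system is expected to forget everything about its initial state except its conserved densities \cite{dr}, \cite{ldm}. But temporal disorder is a very weak source of randomness, since one random matrix per step is shared by infinitely many sites. The entropy per site stays constant in time, even after averaging over the disorder.

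\medskip

We prove that in one dimension this randomness is nevertheless enough, for single realizations and for all initial states. Here is an outline of the results.

Section \ref{setup} introduces translation invariant steps $U_1,U_2,\dots$ on a quantum chain, with $U(k,0)=U_k\cdots U_1$, and establishes a deterministic entropy inequality. Section \ref{rands} contains the main general result, Theorem \ref{main}. Suppose the steps are i.i.d., and let $\cI$ be the set of translation invariant states fixed by every possible step. Then almost surely, for every self-adjoint local observable $F$ with translates $\tau_xF$,
\be\label{intro}
\lim_{n,\ell\ra\infty}\ \sup_{\rho}\ \frac1{n\ell}\sum_{k=0}^{n-1}\sum_{x=1}^{\ell}\rho\big(U(k,0)^*\,\tau_xF\ U(k,0)\big)=\max_{\omega\in\cI}\omega(F).
\ee
The supremum runs over all states of the infinite chain and of all rings of length at least $\ell$, and no relation between $n$ and $\ell$ is imposed. So the states fixed by all steps are the only obstruction to thermalization, and the time needed to reach a given accuracy does not grow with the size of the system.

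The mechanism is an {\it invariance principle}, Theorem \ref{inv}. Suppose that in a stationary regime each step left a trace in the local state. Since information is not destroyed and travels at finite speed, a block of $\ell$ sites would hold an amount of order $\ell$ of information about the past steps. But a block holds only $o(\ell)$ information about a random translation invariant state, because the entropy per site is affine.

We then compute $\cI$. Section \ref{walk} treats the one-dimensional walk of \cite{J}, performed by fermions with an on-site interaction. For any non-trivial interaction and a generic coin distribution, $\cI$ consists of mixtures of infinite temperature states at given density. It follows that the walkers reach local equilibrium, Theorem \ref{loceq}, and that on the ballistic scale their density profile moves rigidly at the one-particle velocity $\overline r$, Corollary \ref{drift}. Section \ref{ising} treats the randomly kicked Ising chain, for which $\cI$ is reduced to the infinite temperature state.

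Section \ref{mark} extends (\ref{intro}) to Hamiltonians driven by a Markov process. It covers for instance
$$
H(t)=\sum_x\big(JZ_xZ_{x+1}+hZ_x+g(t)X_x\big),\qquad Jh\neq0,
$$
where $X_x,Z_x$ are Pauli matrices and $g(t)$ jumps between two arbitrarily close values. Almost surely, every initial state of this chain heats to infinite temperature.

Our method has limits. It is one-dimensional, it gives no rate of convergence, and it does not reach the diffusive scale.

\medskip

We turn to earlier work. The rigorous results on heating in \cite{adhh}, \cite{mz} are upper bounds on its rate. Convergence to equilibrium of an infinite translation invariant system is known for solvable dynamics and suitable initial states, such as free particles \cite{lr} and Clifford automata \cite{guwz}; see \cite{jpt} for the general problem. The results of \cite{pc} concern typical states of high temperature ensembles in finite volume. Circuits with the same random gate throughout a layer are studied in \cite{cshd}, numerically and at large local dimension. Noise acting independently at each site produces entropy at an extensive rate, which is the basis of the classical results \cite{ovy}, \cite{ffl}; quantum chains with local noise are considered in \cite{bbj}, \cite{ad}. We know of no earlier proof of thermalization from all initial states, uniformly in the volume, for an interacting system driven by spatially uniform noise.

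Theorem \ref{inv} is modeled on the invariance principles of Ledrappier \cite{l} and Avila and Viana \cite{av} for cocycles with zero Lyapunov exponents, which go back to Furstenberg \cite{f}. Here the affinity of the entropy replaces the hypothesis on the exponents. Playing a sublinear entropy against the finite range of an automorphism is an idea used by Frisch and Tamuz \cite{ft} for zero entropy subshifts. In return, Proposition \ref{sub} extends their theorem to all subshifts, which answers a question of theirs. Section \ref{ising} uses the polynomial description of Clifford automata \cite{svw} and the fractal automaton of \cite{guwz}. That anticommutation can force an invariant state to be unique was observed in \cite{nt}.

\section{General Setup}\label{setup}

Let $\cA$ be the quasi-local algebra of a chain with Hilbert space $\C^q$ at each site of $\Z$. We write $\cA_\Lambda$ for the observables supported in $\Lambda\subset\Z$, $\tau_x$ for the translations, and $\tr$ for the tracial, or infinite temperature, state. The translation invariant states form a convex set $\cS$, compact and metrizable in the weak-$*$ topology. We set
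\be
\overline F_\ell=\frac1\ell\sum_{x=1}^\ell\tau_xF .
\ee

A {\it step} is an automorphism $\alpha$ of $\cA$ which commutes with the translations. Formally $\alpha(F)=U^*FU$, and a state $\omega$ is mapped to $\omega\circ\alpha$. We consider steps $\alpha_c$ indexed by a Polish space $K$, which are either cellular automata or Hamiltonian evolutions.

\medskip

{\bf Assumption L:} The map $c\mapsto\alpha_c(F)$ is norm continuous for each $F\in\cA$, and one of the following holds with some $R_0<\infty$.\\
a) For all $c$, both $\alpha_c$ and $\alpha_c^{-1}$ map $\cA_{\{0\}}$ into $\cA_{[-R_0,R_0]}$.\\
b) For all $c$, $\alpha_c$ is the evolution from time $0$ to time $1$ generated by $H(t)=\sum_x\tau_xh_c(t)$, where $h_c(t)\in\cA_{[-R_0,R_0]}$ is self-adjoint, piecewise continuous in $t$, and $\|h_c(t)\|\leq R_0$.

\medskip

The inverses $\alpha_c^{-1}$ then satisfy L as well. The same local rule defines a step $\alpha_c^L$ on any sufficiently long ring $\Z/L\Z$, see \cite{sw} for case a). The value $L=\infty$ refers to the infinite chain. For every local $F$ and $\eps>0$, there are $r<\infty$ and $F_c\in\cA_{[-r,r]}$ with $\|F_c\|\leq\|F\|$ such that
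\be\label{loc}
\|\alpha^L_c(F)-F_c\|\leq\eps\quad\mbox{for all $c\in K$ and all large $L\leq\infty$.}
\ee
This is obvious in case a). In case b) it follows from the Lieb-Robinson bound, see \cite{nsy}, which we use in the following form: during a unit time, an observable evolves up to an error $O(e^{-r})$ as if the Hamiltonian were restricted to the sites within distance $r$ of its support.

\subsection{Interacting walkers}\label{model}

Let $a_{x,\sigma}$ be the annihilation operator of a fermion at $x\in\Z$ with coin state $\sigma=\pm$. We set $N_{x,\sigma}=a_{x,\sigma}^*a_{x,\sigma}$ and $N_x=N_{x,+}+N_{x,-}$, and we call $\fA$ the algebra of polynomials in the $a_{x,\sigma},a^*_{x,\sigma}$ which conserve the number of particles. Let $S_\sigma$ move the walkers with coin state $\sigma$ one site to the right, let $\Gamma(C)$ apply the coin matrix $C\in U(2)$ to every walker, and put
\be
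V_r=\sum_xN_{x,+}N_{x+r,-},\qquad r\in\Z .
\ee
One step of the interacting walk, with coupling $\lambda\in\R$, is
\be\label{step}
U(C)=S_+\,e^{i\lambda V_0}\,\Gamma(C).
\ee
These unitaries are formal, but conjugation by each of them is a well defined automorphism of $\fA$. For a fixed coin, such models were studied in \cite{aam}, \cite{bdpt}. For one walker, (\ref{step}) is the walk of \cite{J} with jumps $r(+)=1$, $r(-)=0$ and drift $\overline r=1/2$. The walk with jumps $\pm1$ splits into two uncoupled copies of (\ref{step}), according to the parity of $x+n$ at time $n$.

To fit (\ref{step}) into our setting, give the modes $(x,+)$ and $(x,-)$ the labels $2x$ and $2x+1$. The Jordan-Wigner map embeds $\fA$ in a chain with two qubits per site, so $q=4$. The shift $S_+$ is an on-site exchange of the two modes followed by the translation by one qubit, and the other factors act on-site. Hence (\ref{step}) extends to a family of steps satisfying L a).

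The equilibrium states are the product states $\nu_s$, $s\in[0,1]$, in which each mode has density matrix $sN_{x,\sigma}+(1-s)(1-N_{x,\sigma})$. They are fixed by all the steps (\ref{step}).

\subsection{Entropy}

We write $\Ent$ for the von Neumann entropy of a state on a matrix algebra, and $\Ent_\ell(\omega)$ for the entropy of the restriction of $\omega$ to $\cA_{[1,\ell]}$. The relative entropies $D(\cdot|\cdot)$ and $D_\ell(\cdot|\cdot)$ are defined likewise. We need three known facts.

\begin{itemize}
\item[(E1)] The relative entropy does not increase when both states are composed with a unital $*$-homomorphism \cite{op}.
\item[(E2)] The limit $\lim_\ell\Ent_\ell(\omega)/\ell$ exists on $\cS$ and is affine and upper semicontinuous. Consequently its value at the barycenter of any probability measure on $\cS$ equals its integral. See \cite{br}, Sections 6.2.4 and 4.1.2.
\item[(E3)] If two states on $\C^{d_1}\otimes\C^{d_2}$ are at trace norm distance $\delta\leq1$, their entropies conditioned on the second factor differ by at most $4\delta\ln d_1-2\delta\ln\delta-2(1-\delta)\ln(1-\delta)$, whatever $d_2$ \cite{af}.
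\end{itemize}

Let $m$ be a probability measure on $\cS$ with barycenter $\overline\omega$. The information that $\ell$ sites hold about a state drawn from $m$ is
\be\label{chi}
\chi_\ell(m)=\int D_\ell(\omega|\overline\omega)\,dm(\omega)=\Ent_\ell(\overline\omega)-\int\Ent_\ell(\omega)\,dm(\omega)\in[0,\ell\ln q].
\ee
We denote by $m^c$ the image of $m$ under $\omega\mapsto\omega\circ\alpha_c$.

\begin{prop}\label{info}
i) $\chi_\ell(m)$ is non-decreasing in $\ell$, and it vanishes for all $\ell$ only if $m$ is a Dirac mass.\\
ii) $\lim_{\ell\ra\infty}\chi_\ell(m)/\ell=0$.\\
iii) Under Assumption L, there is a sequence $\eps_R\ra0$ such that for all large $R$ and all $\ell$, $c$, $m$,
\be\label{keep}
\chi_{\ell+2R}(m^c)\geq\chi_\ell(m)-\eps_R .
\ee
\end{prop}

\proof Point i) follows from the first expression in (\ref{chi}) and (E1), and point ii) from the second one and (E2).

For iii), let $\alpha=\alpha_c$, $\Lambda=[1,\ell]$ and $\Lambda'=[1-R,\ell+R]$. If $\kappa:\cA_\Lambda\ra\cA_{\Lambda'}$ is a unital $*$-homomorphism, translation invariance and (E1) give
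$$
\chi_{\ell+2R}(m^c)\geq\int D(\omega\circ\alpha\circ\kappa\,|\,\overline\omega\circ\alpha\circ\kappa)\,dm
=\Ent(\overline\omega\circ\alpha\circ\kappa)-\int\Ent(\omega\circ\alpha\circ\kappa)\,dm .
$$
So it is enough to find $\kappa$ such that
\be\label{kap}
|\Ent(\omega\circ\alpha\circ\kappa)-\Ent_\ell(\omega)|\leq\eps_R/2\quad\mbox{for all states }\omega .
\ee
In case a), we take $R\geq R_0$, $\kappa=\alpha^{-1}$ and $\eps_R=0$.

In case b), let $h_\partial(t)$ be the sum of the terms of $H(t)$ which straddle an endpoint of $\Lambda'$. The evolution $\alpha'_t$ generated by $H(t)-h_\partial(t)$ preserves $\cA_{\Lambda'}$, and we take $\kappa=(\alpha_1')^{-1}$. In the interaction picture,
$$
\alpha\circ\kappa(F)=w(1)^*Fw(1),\qquad i\dot w(t)=\alpha'_t(h_\partial(t))\,w(t),\quad w(0)=1 .
$$
Let $B_r$ be the set of sites within distance $r$ of the two endpoints of $\Lambda'$. By the Lieb-Robinson bound, the generator of $w$ is within $O(e^{-r})$ of a self-adjoint element of $\cA_{B_r}$. Hence there are unitaries $w_r\in\cA_{B_r}$ with $\|w(1)-w_r\|=O(e^{-r})$, where the constants depend only on $R_0$.

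Put $\omega_r=\omega(w_r^*\cdot w_r)$. On $\cA_\Lambda$ we have $\omega_{R-1}=\omega$, and $\omega_r\ra\omega\circ\alpha\circ\kappa$ as $r\ra\infty$. The states $\omega_r$ and $\omega_{r+1}$ are at distance $O(e^{-r})$ and they agree on $\Lambda\setminus B_{r+1}$. Thus $\Ent_\ell(\omega_{r+1})-\Ent_\ell(\omega_r)$ is a difference of entropies of $\Lambda\cap B_{r+1}$ conditioned on $\Lambda\setminus B_{r+1}$. As $|B_{r+1}|\leq4r+6$, this difference is $O(re^{-r})$ by (E3), uniformly in $\ell$. Summing over $r\geq R-1$ yields (\ref{kap}) with $\eps_R=O(Re^{-R})$. \ep

\section{Random framework}\label{rands}

Let $\P$ be a probability measure on $K^\Z$, invariant under the shift $(\theta\xi)_n=\xi_{n+1}$. The step applied at time $n$ is $\alpha_{\xi_n}$, so a state $\rho$ of the system of size $L\leq\infty$ evolves into
\be
\rho_n=\rho\circ\alpha^L_{\xi_1}\circ\cdots\circ\alpha^L_{\xi_n}.
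\ee
Assumption L is in force throughout this section.

\subsection{Invariance principle}

A {\it stationary response} is a measurable map $\omega_0:K^\Z\ra\cS$ such that the states $\omega_n(\xi)=\omega_0(\theta^n\xi)$ satisfy
\be
\omega_n=\omega_{n-1}\circ\alpha_{\xi_n}\qquad\P\mbox{-almost surely.}
\ee
It may a priori depend on the whole sequence $\xi$.

\begin{thm}\label{inv}
Every stationary response $\omega_0$ is almost surely equal to a function of the future $(\xi_n)_{n\geq1}$, and also to a function of the past $(\xi_n)_{n\leq0}$.
\end{thm}

\proof Let $\cF_k=\sigma(\xi_n,\ n>k)$ and $\overline\omega_k=\E(\omega_k|\cF_k)$. Since $\xi_1$ is $\cF_0$-measurable, the state
$$
\widetilde\omega_1:=\E(\omega_1|\cF_0)\quad\mbox{satisfies}\quad\widetilde\omega_1=\overline\omega_0\circ\alpha_{\xi_1},\qquad\E(\widetilde\omega_1|\cF_1)=\overline\omega_1 .
$$
We first show that $\widetilde\omega_1=\over\omega_1$ almost surely.

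Let $m$ be the conditional law of $\omega_0$ given $\cF_0$, so that $m^{\xi_1}$ is the conditional law of $\omega_1$ given $\cF_0$. Let $m'$ be the conditional law of $\widetilde\omega_1$ given $\cF_1$. Define
$$
I_\ell=\E\,\chi_\ell(m),\qquad J_\ell=\E\,\chi_\ell(m').
$$
By (\ref{chi}) and stationarity,
\begin{align*}
I_\ell&=\E\,\Ent_\ell(\overline\omega_1)-\E\,\Ent_\ell(\omega_1)\\
&=\E\big(\Ent_\ell(\overline\omega_1)-\Ent_\ell(\widetilde\omega_1)\big)+\E\big(\Ent_\ell(\widetilde\omega_1)-\Ent_\ell(\omega_1)\big)
=J_\ell+\E\,\chi_\ell(m^{\xi_1}).
\end{align*}
Together with (\ref{keep}), this gives
\be
I_{\ell+2R}\geq I_\ell+J_{\ell+2R}-\eps_R .
\ee
As $J_\ell$ is non-decreasing, we obtain $I_{\ell+2Rk}\geq k(J_\ell-\eps_R)$ for all $k$. On the other hand, $I_{\ell+2Rk}/k\ra0$ as $k\ra\infty$, by Proposition \ref{info} ii) and dominated convergence. Hence $J_\ell\leq\eps_R$ for all large $R$, which means $J_\ell=0$ for all $\ell$. By Proposition \ref{info} i), $m'$ is almost surely a Dirac mass, and $\widetilde\omega_1=\overline\omega_1$.

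By stationarity, $\overline\omega_k=\overline\omega_{k-1}\circ\alpha_{\xi_k}$ for all $k$. Therefore, for every $n\geq1$,
$$
\E(\omega_0|\cF_{-n})=\overline\omega_{-n}\circ\alpha_{\xi_{-n+1}}\circ\cdots\circ\alpha_{\xi_0}=\overline\omega_0 .
$$
Martingale convergence yields $\omega_0=\overline\omega_0$, which is a function of the future. For the second statement, apply the first one to the sequence $(\xi_{1-n})_{n\in\Z}$ and the steps $\alpha_c^{-1}$. \ep

\begin{rem}
On $\Z^d$, cubes of side $\ell$ only satisfy $\chi_\ell=o(\ell^d)$, which is compatible with a growth linear in $\ell$ when $d\geq2$. This is why we work in one dimension.
\end{rem}

\subsection{Long time behavior}

We call $\xi\in K^\Z$ {\it typical} if $\frac1n\sum_{k<n}\delta_{\theta^k\xi}$ converges weakly to $\P$. This property depends only on $\xi_1,\xi_2,\dots$, and it holds almost surely if $\P$ is ergodic. For a self-adjoint local observable $F$, we define
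\be\label{defM}
M_{n,\ell}(F)=\sup_{\ell\leq L\leq\infty}\ \sup_\rho\ \frac1n\sum_{k=0}^{n-1}\rho_k(\overline F_\ell),
\ee
where $\rho$ runs over all states of the system of size $L$. The supremum is taken at fixed $\xi$. Note that $\max(M_{n,\ell}(F),M_{n,\ell}(-F))$ bounds the operator norm of the space-time average of $F$ in the Heisenberg picture.

\begin{prop}\label{kb}
Let $\xi$ be typical. For every self-adjoint local $F$, there is a stationary response such that
$\limsup_{n,\ell\ra\infty}M_{n,\ell}(F)=\E\,\omega_0(F)$.
\end{prop}

\proof Choose a sequence of quadruples $(n,\ell,L,\rho)$, with $n,\ell\ra\infty$, which realizes the upper limit. Let $\widehat\rho_k\in\cS$ be obtained by restricting $\rho_k$ to $[1,\ell]$, repeating this state periodically as a product state on $\Z$, and averaging over $\ell$ consecutive translations. For $O\in\cA_{[-r,r]}$,
\be\label{hat}
|\widehat\rho_k(O)-\rho_k(\overline O_\ell)|\leq4r\|O\|/\ell .
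\ee
By (\ref{hat}) and (\ref{loc}), for each local $O$,
\be\label{pseudo}
\sup_k\big|\widehat\rho_{k+1}(O)-\widehat\rho_k(\alpha_{\xi_{k+1}}(O))\big|\ra0
\ee
along our sequence. The probability measures $\frac1n\sum_{k<n}\delta_{(\theta^k\xi,\widehat\rho_k)}$ on $K^\Z\times\cS$ are tight, because $\xi$ is typical and $\cS$ is compact. Let $\pi$ be a limit point. Its first marginal is $\P$. By (\ref{pseudo}), it is invariant under the continuous map $(\xi',\omega)\mapsto(\theta\xi',\omega\circ\alpha_{\xi'_1})$.

Disintegrate $\pi$ over $\P$ into measures $\pi_{\xi'}$ on $\cS$. Since $\theta$ is invertible, invariance means that $\pi_{\theta\xi'}=(\pi_{\xi'})^{\xi'_1}$ almost surely. So the barycenter $\omega_0(\xi')$ of $\pi_{\xi'}$ is a stationary response. By (\ref{hat}), the upper limit equals $\int\omega(F)\,d\pi=\E\,\omega_0(F)$. \ep

Suppose now that the $\xi_n$ are i.i.d.\ with law $\mu$. We take $K$ to be the support of $\mu$ and set
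\be
\cI=\{\omega\in\cS\ |\ \omega\circ\alpha_c=\omega\ \mbox{ for all }c\in K\}.
\ee
This is a compact set containing $\tr$.

\begin{thm}\label{main}
Let the steps be i.i.d.\ and satisfy Assumption L. For every typical sequence $\xi$, hence almost surely, and for every self-adjoint local observable $F$,
\be
\lim_{n,\ell\ra\infty}M_{n,\ell}(F)=\max_{\omega\in\cI}\omega(F).
\ee
\end{thm}

\proof The past and the future are independent. By Theorem \ref{inv}, a stationary response is therefore almost surely equal to a constant state $\omega$. It satisfies $\omega=\omega\circ\alpha_c$ for $\mu$-almost all $c$, hence for all $c\in K$ by continuity. Proposition \ref{kb} gives the upper bound. For the lower bound, take $L=\infty$ and $\rho\in\cI$ in (\ref{defM}). \ep

When $\cI$ is a single point, the quantum fluctuations are controlled too, and equilibrium holds at most times and not merely on average.

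\begin{cor}\label{heat}
If $\cI=\{\tr\}$, then for every typical $\xi$ and every self-adjoint local $F$,
\be\label{heats}
\lim_{n,\ell\ra\infty}\ \sup_{\ell\leq L\leq\infty}\ \sup_\rho\ \frac1n\sum_{k=0}^{n-1}\rho_k\Big(\big(\overline F_\ell-\tr F\big)^2\Big)=0 .
\ee
Conversely, (\ref{heats}) for all such $F$ implies $\cI=\{\tr\}$.
\end{cor}

\proof We may assume $\tr F=0$. Fix $b$ and let $O=\overline F_b$. Then $\|\overline F_\ell-\overline O_\ell\|\leq2b\|F\|/\ell$, and $(\overline O_\ell)^2\leq\overline{(O^2)}_\ell$ by operator convexity of the square. By Theorem \ref{main}, the upper limit in (\ref{heats}) is at most $\tr(O^2)$, which tends to $0$ as $b\ra\infty$. For the converse, take $\rho\in\cI$ and use $\rho(F)^2\leq\rho((\overline F_\ell)^2)$. \ep

\begin{rem}
If $K$ is finite and $\mu$ is uniform, the typical sequences are the normal ones. The results thus apply to explicit deterministic drives, such as the Champernowne sequence.
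\end{rem}

\subsection{Spatial means}\label{means}

To compute $\cI$, we shall use the following standard facts, see \cite{br}, Section 4.3. Let $\omega\in\cS$, and let $\cA$ act in its GNS representation, with cyclic vector $\Omega$. For $p\geq1$, the strong limit
\be
E_p(F)=\lim_{n\ra\infty}\frac1n\sum_{y=1}^n\tau_{py}F
\ee
exists and belongs to the center of the von Neumann algebra $\cA''$. We have $E_p(F)\Omega=P_pF\Omega$, where $P_p$ is the orthogonal projector on the $\tau_p$-invariant vectors. Let $m_p$ be the unique decomposition of $\omega$ into $\tau_p$-ergodic states $\eta$. The von Neumann algebra generated by the $E_p(F)$ is isomorphic to $L^\infty(m_p)$, with $E_p(F)$ corresponding to the function $\eta\mapsto\eta(F)$. By uniqueness, any step which fixes $\omega$ preserves $m_p$.

\section{Local equilibrium of interacting walkers}\label{walk}

We return to the walk (\ref{step}), with i.i.d.\ coins of law $\mu$ on $U(2)$.

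\medskip

{\bf Assumption C:} The scalars and the matrices $C^{-1}C'$, with $C,C'$ in the support of $\mu$, generate a dense subgroup of $U(2)$.

\medskip

This holds if $\mu$ has an absolutely continuous part, however concentrated, and also for almost every choice of three coins as the support. We assume C and $e^{i\lambda}\neq1$ in the statements of this section.

\subsection{Invariant states}

Fix $\omega\in\cI$. We are interested in its restriction to $\fA$ only, so we average $\omega$ over the gauge transformations $\Gamma(e^{i\phi})$, which commute with the steps. Let $G$ be the group of formal unitaries whose action on $\fA$ fixes $\omega$. It contains the translation $S_+S_-$.

\begin{lem}\label{group}
$G$ contains $\Gamma(C)$ for all $C\in U(2)$, as well as
$$
W=S_+e^{i\lambda V_0}\qquad\mbox{and}\qquad T_r=e^{i\lambda(V_r+V_{r+1})},\quad r\in\Z .
$$
\end{lem}

\proof The matrices $C$ such that $\Gamma(C)\in G$ form a closed group. As $U(C)^{-1}U(C')=\Gamma(C^{-1}C')$, this group is $U(2)$ by Assumption C. Hence $W\in G$. Exchanging the coin states gives $W'=S_-e^{i\lambda V_0}\in G$, and therefore $S_+^2=WW'^{-1}S_+S_-\in G$. Finally $S_+^{-1}V_rS_+=V_{r+1}$, so that $W^2=S_+^2T_0$ and $W^{-1}T_rW=T_{r+1}$. \ep

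The occupation numbers $N_{x,\sigma}$ commute. Let $\Q$ be their joint law in the state $\omega$. Since $W$ acts on them as $S_+$ does, $\Q$ is invariant under $S_+$ and $S_-$ separately.

\begin{lem}\label{per}
$\Q$-almost surely, if one of the sequences $(N_{x,+})_x$, $(N_{x,-})_x$ is periodic on a half-line, then all modes are empty or all modes are occupied.
\end{lem}

\proof By symmetry we consider $(N_{x,+})_x$. If it is $p$-periodic on a half-line, it is almost surely $p$-periodic on $\Z$, since the position of the first defect would otherwise be uniformly distributed on $\Z$.

Fix $x$ and $p$. Under $m_p$, the matrix $Q=(\eta(a_{x,\sigma}^*a_{x,\sigma'}))_{\sigma,\sigma'}$ satisfies $0\leq Q\leq1$. By Lemma \ref{group}, its law is invariant under unitary conjugation. If $Q_{++}=0$, the first basis vector is in the kernel of $Q$, and by invariance this almost surely forces $Q=0$. In the same way, $Q_{++}=1$ forces $Q=1$.

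Now $(Q_{++},Q_{--})$ has the law of the ergodic averages of $(N_{x+py,+},N_{x+py,-})_{y}$ under $\Q$. So if $(N_{x,+})_x$ is $p$-periodic, the second average almost surely equals $N_{x,+}\in\{0,1\}$. This average is a conditional expectation of $N_{x,-}$, whence $N_{x,-}=N_{x,+}$. By the invariance of $\Q$ under $S_+$, we also have $N_{x,-}=N_{x-1,+}$. Both identities hold for all $x$, so the configuration is constant. \ep

The next lemma shows that the operations $T_r$, although they act globally, dephase each mode.

\begin{lem}\label{deph}
We have $\omega([N_{x,\sigma},F])=0$ for all $x,\sigma$ and all $F\in\fA$.
\end{lem}

\proof The algebra $\fA$ is spanned by the products $F$ of factors $a_{x,\sigma}$, $a^*_{x,\sigma}$, $N_{x,\sigma}$ on distinct modes, with as many creators as annihilators. They satisfy $[N_{x,\sigma},F]=e_{x,\sigma}F$ with $e_{x,\sigma}\in\{0,\pm1\}$. We must show that $\omega(F)=0$ if $e\neq0$.

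For $r\geq r_0$, with $r_0$ larger than the diameter of the support of $F$, we have $T_rFT_r^{-1}=F\phi_r^+\phi_r^-$, where
\begin{align*}
\phi_r^+&=\exp\Big(i\lambda\sum_x(e_{x,-}+e_{x+1,-})N_{x-r,+}\Big),\\
\phi_r^-&=\exp\Big(i\lambda\sum_x(e_{x,+}+e_{x-1,+})N_{x+r,-}\Big).
\end{align*}
The $T_r$ commute with the occupation numbers. Hence $\omega(F)=\omega\big(F\prod_{r=r_0}^{r_1}(\phi_r^+\phi_r^-)^{k_r}\big)$ for all integers $k_r$. Taking Ces\`aro means over each $k_r$ replaces the product by the projector on $\{\phi_r^+\phi_r^-=1,\ r_0\leq r\leq r_1\}$. The operator $F^*F$ is a function of the occupation numbers. By the Cauchy-Schwarz inequality and the limit $r_1\ra\infty$,
\be\label{cs}
|\omega(F)|^2\leq\int_B F^*F\,d\Q,\qquad B=\{\phi_r^+\phi_r^-=1\ \mbox{ for all }r\geq r_0\}.
\ee
As $F$ contains both a creator and an annihilator, $F^*F$ vanishes on the empty and on the full configuration.

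Suppose that $e_{\cdot,-}\neq0$, the other case being symmetric. By Poincar\'e recurrence, almost every configuration of $B$ returns to $B$ under $S_+^j$ for some $j\geq1$. This map changes $\phi_r^+$ into $\phi^+_{r+j}$ and leaves $\phi_r^-$ alone. Hence
$$
\phi^+_{r+j}=\phi^+_r\qquad\mbox{for all }r\geq r_0 .
$$
The leftmost occupation number in this relation enters through a factor $e^{\pm i\lambda N_{y,+}}$. Since $e^{i\lambda}\neq1$, it is determined by a fixed finite number of its right neighbors, by a rule independent of $r$. So $(N_{x,+})_x$ is periodic on a left half-line. By Lemma \ref{per}, the integral in (\ref{cs}) vanishes. \ep

\begin{prop}\label{class}
On $\fA$, every $\omega\in\cI$ is a mixture of the states $\nu_s$.
\end{prop}

\proof The set of $O\in\fA$ such that $\omega([O,F])=0$ for all $F\in\fA$ is a $*$-algebra, because $[OO',F]=[O,O'F]+[O',FO]$. It is invariant under $G$, and it contains the $N_{x,\sigma}$ by Lemma \ref{deph}. Acting with the $\Gamma(C)$ and then with $W$, we find that it contains $a_{x,+}^*a_{x,-}$ and $a^*_{x+1,+}a_{x,-}$. These operators and their adjoints generate $\fA$. Thus $\omega$ is invariant under conjugation by all unitaries of $\fA$, and in particular under the finite permutations of the modes. By de Finetti's theorem, $\Q$ is a mixture of Bernoulli measures. Lemma \ref{deph} shows that $\Q$ determines $\omega$ on $\fA$. \ep

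\subsection{Dynamics}

For $F\in\fA$ self-adjoint, $\nu_s(F)$ is a polynomial in $s$. Let $\widehat s_b=\frac1{2b}\sum_{x=1}^bN_x$ be the density in a block of $b$ sites. The observable
\be
\Delta_b=\overline F_b-\nu_{\widehat s_b}(F)
\ee
compares the mean of $F$ over the block with its equilibrium value at that density.

\begin{thm}\label{loceq}
Assume C and $e^{i\lambda}\neq1$. For every typical sequence of coins and every self-adjoint $F\in\fA$,
\be\label{le}
\lim_{n,\ell\ra\infty}M_{n,\ell}(F)=\max_{s\in[0,1]}\nu_s(F)\qquad\mbox{and}\qquad
\lim_{n,\ell\ra\infty}M_{n,\ell}(\Delta_b^2)=O(1/b).
\ee
\end{thm}

\proof The first identity follows from Theorem \ref{main} and Proposition \ref{class}. Apply it to $\Delta_b^2$, and note that the variances of $\overline F_b$ and $\widehat s_b$ in the product state $\nu_s$ are $O(1/b)$, uniformly in $s$. \ep

\begin{rem}
The interaction is essential. For $\lambda=0$, the quasi-momentum $v$ of each walker is conserved, which is why the diffusion matrix of \cite{J} depends on $v$. Every quasi-free state whose symbol is a scalar function of $v$ then belongs to $\cI$, and (\ref{le}) fails.
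\end{rem}

We now obtain the many-body counterpart of the drift found in \cite{J}. It holds in operator norm, hence for all initial states.

\begin{cor}\label{drift}
Under the same hypotheses, on the infinite chain, for any $f\in C_c^2(\R)$,
$$
\lim_{n\ra\infty}\Big\|\,U(n,0)^*\Big(\frac1n\sum_xf\Big(\frac xn-\overline r\Big)N_x\Big)U(n,0)-\frac1n\sum_xf\Big(\frac xn\Big)N_x\Big\|=0 .
$$
\end{cor}

\proof Let $\Pi_k=\frac1n\sum_xf(\frac{x-k\overline r}n)N_x$ and $F=N_{0,+}-N_{0,-}$. The coin and the interaction commute with $\Pi_{k-1}$, so the operator inside the norm equals
$$
\sum_{k=1}^nU(k,0)^*\big(\Pi_k-S_+\Pi_{k-1}S_+^{-1}\big)U(k,0).
$$
By Taylor's formula with $\overline r=1/2$, this is
$$
\frac1{2n^2}\sum_{k=1}^n\sum_xf'\Big(\frac{x-k\overline r}n\Big)\,U(k,0)^*\,\tau_xF\ U(k,0)+O(1/n).
$$
Replace $f'$ by a constant on space-time squares of side $\delta n$, at a cost $O(\delta)$. The sum over a square is a difference of two sums over rectangles based at time $0$. Since $\nu_s(F)=0$ for all $s$, each of them is $o(n^2)$ in norm, by (\ref{le}) applied to $\pm F$. Let $n\ra\infty$, then $\delta\ra0$. \ep

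\section{Example of heating to infinite temperature}\label{ising}

We now consider a model without conserved quantity. Let $q=2$, and let $X_x,Y_x,Z_x$ be the Pauli matrices at site $x$. In this section, $G$ is the group of steps generated by the flows of the three Hamiltonians
\be\label{three}
\sum_xX_x,\qquad\sum_xZ_x,\qquad\sum_xZ_xZ_{x+1}.
\ee
Its elements map local observables to local observables, and it contains all uniform rotations of the spins. We show that $\tr$ is the only state in $\cS$ fixed by $G$.

\subsection{Pauli strings}

Let $\F_2$ be the field with two elements. Up to a phase, a finite product of Pauli matrices reads $\prod_xX_x^{v_{1,x}}Z_x^{v_{2,x}}$. We encode it by the column $v=(v_1,v_2)$ of Laurent polynomials $v_i=\sum_xv_{i,x}u^x\in\F_2[u,u^{-1}]$. Translation is multiplication by $u$. Two strings anticommute if and only if
$$
\{w,v\}:=\sum_x(w_{1,x}v_{2,x}+w_{2,x}v_{1,x})=1 .
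$$
This pairing still makes sense when $v$ is an infinite series.

The uniform rotations which permute the axes act on $v$ as the group $SL_2(\F_2)$. Conjugation by $\exp(i\frac\pi4\sum_x(1-Z_x)(1-Z_{x+1}))$ fixes $Z_x$ and maps $X_x$ to $Z_{x-1}X_xZ_{x+1}$, so it adds $(u+u^{-1})v_1$ to $v_2$. Let $\cG$ be the group generated by these matrices. Each of its elements is implemented by an element of $G$. It contains
\be
A=\begin{pmatrix}\beta&1\\1&0\end{pmatrix},\qquad\beta=u^{-1}+1+u .
\ee
The $\F_2$-linear span of $\cG$ is a ring which contains $M_2(\F_2)$ and $(u+u^{-1})E_{21}$, where $E_{21}$ is the matrix unit. Hence it contains $(u^j+u^{-j})E_{21}$ for all $j$.

\begin{lem}\label{strings}
Let $v_1\neq0$. As $k\ra\infty$, the strings $u^{2^k}A^{2^k}v$ converge coefficientwise to a series $v^\infty$. For every $x\in\Z$, with at most one exception, there is $B_x\in\cG$ such that
\be\label{anti}
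\{u^{x+py}B_xv,\,v^\infty\}=1\qquad\mbox{for all }y\geq1,
\ee
provided $p=3\cdot2^i$ with $i$ large enough, depending on $x$.
\end{lem}

\proof Squaring $A^2=\beta A+1$ repeatedly, we get in the field of Laurent series in $u$
$$
u^{2^k}A^{2^k}=(u\beta)^{2^k}\Big(\beta^{-1}A+\sum_{j=1}^k\beta^{-2^j}\Big).
$$
Here $(u\beta)^{2^k}=1+u^{2^k}+u^{2^{k+1}}$ tends to $1$, and $\beta^{-1}=(u+u^2)/(1+u^3)$. Hence $v^\infty=(fA+g)v$, with
$$
f=\beta^{-1}=\sum_{x\geq1,\ 3\nmid x}u^x,\qquad g=\sum_{j\geq1}f(u^{2^j})=\sum_{x\geq1,\ 3\nmid x}{\rm val}(x)\,u^x,
$$
where ${\rm val}(x)$ is the exponent of $2$ in $x$.

Let $\widetilde f,\widetilde g$ be the same sums extended over all $x\in\Z$ with $3\nmid x$, and put $\widetilde v=(\widetilde fA+\widetilde g)v$. If $p=3\cdot2^i$, $y\geq1$ and $|j|<2^i$, the coefficients of $u^{py+j}$ in $f,g$ are those of $u^j$ in $\widetilde f,\widetilde g$. So for every finite string $w$ and all large $i$,
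$$
\{u^{py}w,v^\infty\}=\{w,\widetilde v\}\qquad\mbox{for all }y\geq1 .
$$

Call $x$ exceptional if $\{u^xBv,\widetilde v\}=0$ for all $B\in\cG$. Every other $x$ satisfies (\ref{anti}). Let $c(x)=\{u^xE_{21}v,\widetilde v\}$. It is the coefficient of $u^x$ in
$$
v_1(u^{-1})\,v_1(u)\,\widetilde g+v_1(u^{-1})\,(Av)_1\,\widetilde f .
$$
If $x$ is exceptional, linearity in $B$ gives $c(x+j)=c(x-j)$ for all $j$. With two exceptional points, $c$ would be periodic. As $\widetilde f$ is periodic and $v_1\neq0$, the series $\widetilde g$ would then be annihilated by a non-zero Laurent polynomial. Over a finite field, this makes $\widetilde g$ periodic. It would thus have a period $2^ab$ with $b$ an odd multiple of $3$. But its coefficients at $2^{a+1}$ and $2^{a+1}+2^ab$ are $a+1$ and $a$ modulo $2$, a contradiction. \ep

\subsection{Random dynamics}

Let $\omega\in\cS$ be fixed by $G$. With the notation of Section \ref{means}, let $z_p(F)$ be the support projection of the central operator $E_p(F)$. It corresponds to the indicator function of $\{\eta\,|\,\eta(F)\neq0\}$.

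\begin{lem}\label{supp}
For every local $F$, every $\gamma\in G$ and every $p$, we have $z_p(\gamma(F))=z_p(F)$.
\end{lem}

\proof It is enough to consider one of the three flows $\gamma_t$. The sets $\Sigma_t=\{\eta\,|\,\eta(\gamma_tF)=0\}$ all have the same measure, since $m_p$ is invariant. For each $\eta$, the function $t\mapsto\eta(\gamma_tF)$ is a trigonometric polynomial, so it vanishes either identically or on a discrete set. By Fubini's theorem,
$$
m_p(\Sigma_0)=\int_0^1m_p(\Sigma_t)\,dt=m_p\Big(\bigcap_{t\in\R}\Sigma_t\Big).
$$
Hence each $\Sigma_t$ agrees with $\Sigma_0$ up to a null set. \ep

\begin{prop}\label{uniq}
The only translation invariant state fixed by the three flows (\ref{three}) is $\tr$.
\end{prop}

\proof Let $F$ be a self-adjoint Pauli string encoded by $v\neq0$. We have to show that $\omega(F)=0$. After a rotation, we may assume $v_1\neq0$. Let $\gamma_A\in G$ implement $A$, and let $F^\infty\in\cA''$ be a weak limit point of the unitaries
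$$
F^{(k)}=\tau_{2^k}\,\gamma_A^{2^k}(F).
$$

Take a non-exceptional $x$ in Lemma \ref{strings}, let $\gamma\in G$ implement $B_x$, and let $p$ be as in (\ref{anti}). For each $y\geq1$, the string $\tau_{py}\gamma(\tau_xF)$ anticommutes with $F^{(k)}$ for all large $k$, hence with $F^\infty$. So $E_p(\gamma(\tau_xF))$ anticommutes with $F^\infty$. It is central, and therefore $F^\infty E_p(\gamma(\tau_xF))=0$. By Lemma \ref{supp},
\be\label{zero}
F^\infty E_p(\tau_xF)=0 .
\ee
Average (\ref{zero}) over $\ell$ consecutive non-exceptional values of $x$, with a common $p$, and apply the result to $\Omega$. Since $P_pP_1=P_1$, we obtain
$$
\|F^\infty E_1(F)\Omega\|\leq\|\overline F_\ell\Omega-P_1F\Omega\| ,
$$
and the right hand side tends to $0$ as $\ell\ra\infty$. Thus $E_1(F)F^\infty\Omega=0$, which means that $zF^\infty\Omega=0$ for $z=z_1(F)$.

On the other hand, the vector $z\Omega$ is translation invariant, and $z=z_1(F^{(k)})$ by Lemma \ref{supp}. Hence for all $k$,
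$$
\langle z\Omega|F^{(k)}\Omega\rangle=\langle z\Omega|E_1(F^{(k)})\Omega\rangle=\langle\Omega|E_1(F^{(k)})\Omega\rangle=\omega(F^{(k)})=\omega(F).
$$
Passing to the weak limit gives $\omega(F)=\langle\Omega|zF^\infty\Omega\rangle=0$. \ep

\begin{thm}\label{kick}
Consider the kicked Ising chain
\be
U_n=\exp\Big(iJ\sum_xZ_xZ_{x+1}\Big)\bigotimes_xC_n ,
\ee
where $J/\pi$ is irrational and the $C_n\in U(2)$ are i.i.d.\ with a law satisfying Assumption C. Then (\ref{heats}) holds for every typical sequence of kicks.
\end{thm}

\proof As in Lemma \ref{group}, a state in $\cI$ is fixed by all uniform rotations, and then by the Ising flow at time $J$. This flow is $\pi$-periodic, so the state is fixed by the whole flow. Proposition \ref{uniq} and Corollary \ref{heat} conclude the proof. \ep

\begin{rem}
The same holds for brickwork circuits of qubits in which one random gate is repeated throughout each layer, under the analog of Assumption C in $U(4)$. Group the qubits in pairs, so that a step is an on-site gate followed by the translation by one qubit. A state in $\cI$ is then fixed by all on-site gates and by this translation, hence by the flows (\ref{three}).
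\end{rem}

\section{Generalization}\label{mark}

Independence was not used in Theorem \ref{inv} and Proposition \ref{kb}. We can therefore treat the many-body version of the Markovian models of \cite{p}, \cite{hks}.

Let $H_i=\sum_x\tau_xh_i$ be finitely many Hamiltonians, with $h_i$ local. Let $\zeta(t)$ be a stationary irreducible Markov jump process on their index set. The state $\rho_t$ now evolves under $H_{\zeta(t)}$, and $\cI$ denotes the set of states in $\cS$ fixed by the flow $\alpha^i_t$ of each $H_i$.

\begin{thm}\label{cont}
Almost surely, for every self-adjoint local $F$,
\be\label{ct}
\lim_{T,\ell\ra\infty}\ \sup_{\ell\leq L\leq\infty}\ \sup_\rho\ \frac1T\int_0^T\rho_t(\overline F_\ell)\,dt=\max_{\omega\in\cI}\omega(F).
\ee
If $\cI=\{\tr\}$, then (\ref{heats}) holds with the sum over $k$ replaced by this time average.
\end{thm}

\proof Fix $\delta=2^{-k}$ and let $\xi_n$ be the path of $\zeta$ on $[(n-1)\delta,n\delta]$, recorded through its successive values and jump times. This is a stationary ergodic sequence in a countable union of simplices. After rescaling time, the corresponding steps satisfy L b).

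By Theorem \ref{inv}, a stationary response is a function of $(\zeta(t))_{t\geq0}$ and also of $(\zeta(t))_{t\leq0}$. These are independent given $\zeta(0)$. So the response has the form $\omega^{\zeta(0)}$, with deterministic states $\omega^i$.

For any indices $i,i',j$ and any $\eps>0$, the paths from $i$ to $i'$ which spend all but a time $\eps$ at $j$ have positive probability. Letting $\eps\ra0$, we get $\omega^{i'}=\omega^i\circ\alpha^j_\delta$. Hence the $\omega^i$ all coincide, and they belong to the set $\cI_\delta$ of states in $\cS$ fixed by every $\alpha^j_\delta$.

The derivative of $\rho_t(\overline F_\ell)$ is bounded uniformly in $\rho$, $\ell$ and $L$, so the time average differs from its Riemann sum by $O(\delta)$. By Proposition \ref{kb}, the upper limit in (\ref{ct}) is at most $\max_{\cI_\delta}\omega(F)+O(\delta)$. As $k\ra\infty$, the compact sets $\cI_\delta$ decrease to $\cI$, which gives the upper bound. The lower bound and the last statement are proved as in Section \ref{rands}. \ep

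\begin{cor}\label{chains}
We have $\cI=\{\tr\}$, so that almost surely all initial states heat to infinite temperature, for the following spin $1/2$ chains.\\
i) $H(t)=\sum_x(JZ_xZ_{x+1}+hZ_x+g_{\zeta(t)}X_x)$, where $Jh\neq0$ and the $g_i$ are not all equal.\\
ii) $H(t)=\sum_x(\vec\sigma_x\cdot J\vec\sigma_{x+1}+\vec B_{\zeta(t)}\cdot\vec\sigma_x)$ with $\vec\sigma=(X,Y,Z)$, where the vectors $\vec B_i$ do not lie on a line, the real $3\times3$ matrix $J$ has non-zero trace, and $J+J^T$ is not a multiple of the identity.
\end{cor}

\proof Let $\omega\in\cI$. The flow of a translation invariant finite range Hamiltonian $H$ fixes $\omega$ if and only if $\omega([H,F])=0$ for all local $F$, because the local observables are a core for its generator, see \cite{br}, Section 6.2.1. These Hamiltonians thus form a vector space ${\cal V}$. It is stable under the rotations which fix $\omega$.

In case i), taking a difference shows that $\sum_xX_x\in{\cal V}$. The rotation by $\pi$ which it generates reverses the sign of $h$ and not that of $J$. So ${\cal V}$ contains the three Hamiltonians (\ref{three}).

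In case ii), the differences generate the rotations about two distinct axes, hence all rotations. So ${\cal V}$ contains all uniform fields, and all interactions whose matrix lies in the span of the $SO(3)$-orbit of $J$. The scalar, antisymmetric and traceless symmetric matrices carry inequivalent irreducible representations of $SO(3)$. Under our hypotheses, this span therefore contains all symmetric matrices.

In both cases Proposition \ref{uniq} applies. \ep

Some restriction on the parameters is needed. For $h=0$ the first chain is a free fermion system, with conserved quantities common to all values of $g$. For $J$ scalar, the second one conserves the length of the total spin.

\medskip

The invariance principle also has a commutative version. A subshift is a non-empty closed shift invariant subset $\Sigma$ of $\{1,\dots,q\}^\Z$, and an automorphism of $\Sigma$ is a homeomorphism which commutes with the shift. Frisch and Tamuz \cite{ft} proved the following statement for subshifts of zero entropy and asked whether it holds in general. Further cases are treated in \cite{ck}.

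\begin{prop}\label{sub}
Every subshift carries a probability measure invariant under all its automorphisms.
\end{prop}

\proof Let $\cS$ be the set of shift invariant probability measures on $\Sigma$, and let $\Ent_\ell$ be the Shannon entropy of $\ell$ consecutive symbols. Take for $K$ a finite set of automorphisms, acting on $\cS$ by push-forward. Their inverses are block codes of some finite range $R$. So Proposition \ref{info} holds with $\eps_R=0$, by the classical versions of (E1) and (E2). The proof of Theorem \ref{inv} uses nothing else.

Draw the $\xi_n$ independently and uniformly from $K$. A stationary response exists, by the construction of Proposition \ref{kb} applied to any orbit in $\cS$. By Theorem \ref{inv} it is constant, hence fixed by all elements of $K$. The sets of measures fixed by the individual automorphisms are thus compact and have the finite intersection property. \ep

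\end{document}
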